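# Null controllability of the Stokes system in polyhedra and three-sphere inequalities at conical points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lebeau–Robbiano spectral inequality for the Stokes operator with the no-slip condition in every Lipschitz polyhedron of $\mathbb R^d$, and more generally in domains with analytic faces, edges and conical points. The rate $e^{C\sqrt\lambda}$ is sharp, and it suffices to observe $d-1$ components of the velocity on a set of positive measure. Hence the Stokes system is null controllable in these domains at cost $e^{C/T}$, and for $d=2,3$ the Navier–Stokes system is locally null controllable. With a weaker rate and all components observed, parts of the boundary may be merely $C^1$. The main tool is a three-sphere inequality with partial data whose exponent decays more slowly than any prescribed power of the distance to a conical point. It is obtained by applying the map $z\mapsto z^{1/n}$ to a complexified dilation parameter.

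## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded domain and let $\omega\subset\Omega$. The Stokes system

$$
\begin{cases}
\partial_tu-\Delta u+\nabla p=f\mathbf 1_\omega,\quad \operatorname{div}u=0&\text{in }(0,T)\times\Omega,\\
u=0&\text{on }(0,T)\times\partial\Omega,\\
u(0)=u_0&\text{in }\Omega
\end{cases}\tag{1.1}
$$

is *null controllable* if for each $u_0$ some force $f$ gives $u(T)=0$. For smooth domains this was proved with Carleman estimates by Imanuvilov [13] and by Fernández-Cara, Guerrero, Imanuvilov and Puel [9]. Coron and Guerrero [5] removed one component of the control. Chaves-Silva and Lebeau [3] established the analogue of the spectral inequality of Lebeau and Robbiano [14], and with it the cost $e^{C/T}$. See [4] for measurable control sets, and [12, Proposition 3.1] for a spectral inequality with one component unobserved.

Many standard flow domains, such as cavities, steps and finite pipes, have corners. The usual Carleman weight is constant on the boundary and has a nonvanishing gradient there, which is impossible at a corner. For the heat equation, polyhedra were treated by Apraiz, Escauriaza, Wang and Zhang [1] through a log-convexity property of harmonic functions in star-shaped domains. That argument does not carry over to (1.1), because the vorticity solves the heat equation but satisfies no local boundary condition. To our knowledge, the null controllability of (1.1) from a small interior ball was open even in a square or a cube.

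In this paper we settle the question for all Lipschitz polyhedra, convex or not, and for their curved analogues. For example, let $\Omega=(0,1)^3$, let $\omega$ be any subset of positive measure, and let $0<T\le1$. Then every solenoidal $u_0\in L^2$ with zero normal trace is driven to rest at time $T$ by a force

$$f=(f_1,f_2,0),\qquad \|f\|_{L^2}\le e^{C/T}\|u_0\|_{L^2}.$$

The guiding idea comes from Nguyen's work on plasmonic cloaking [20]. He uses the conformal map $z\mapsto z^{1/n}$ around a set of codimension two to obtain three-sphere inequalities with partial data whose exponent is arbitrarily close to $1$. Chains of balls give only a small exponent, whereas his application needs more than $1/2$. We meet the same threshold for the exponent per dyadic step towards a corner. The Stokes system has no conformal invariance, so we do not apply the map to the space variables. We apply it to the parameter of the dilations centred at the corner, after continuing the velocity in this parameter to a sector of arbitrarily large opening on the Riemann surface of the logarithm.

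The continuation is proved by the nested-ball method of Morrey and Nirenberg [19]. It is related to Lewy's continuation of harmonic functions around a planar corner [15] and to weighted analytic regularity in polyhedra [6]. What matters here is that the opening is arbitrary and that the growth in the spectral parameter is controlled. For analytic boundaries, analyticity was used in place of Carleman estimates by Escauriaza, Montaner and Zhang [8].

**Outline of the paper.** Section 2 contains the statements. The three-sphere inequality is proved in Section 3, the spectral inequalities in Section 4, and the controllability results in Section 5.

## 2. Spectral inequalities in domains with corners

Throughout, $d\ge2$ and $\Omega\subset\mathbb R^d$ is a bounded connected open set which is locally the region above a Lipschitz graph. We write $B_r=B(0,r)$, $\delta(x)=\operatorname{dist}(x,\partial\Omega)$ and $\|\cdot\|=\|\cdot\|_{L^2(\Omega)}$. Set

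$$V=\{u\in H^1_0(\Omega)^d:\operatorname{div}u=0\},$$

and let $H$ be the closure of $V$ in $L^2(\Omega)^d$. Fields are extended by zero outside $\Omega$.

The Stokes operator $\mathcal L$ is the self-adjoint operator in $H$ associated with the form $\int\nabla u:\nabla\varphi$ on $V$. For $\lambda\ge1$, let $E_\lambda$ be the span of its eigenfields with eigenvalues at most $\lambda$, and put $N=\sqrt\lambda$. For $u\in E_\lambda$,

$$\mathcal Lu\in E_\lambda,\qquad\|\mathcal Lu\|\le N^2\|u\|,\qquad\|\nabla u\|\le N\|u\|.\tag{2.1}$$

A *Lipschitz cone* is either $\mathbb R^d$ or, in some orthonormal frame, the open region above the graph of a Lipschitz function that is positively homogeneous of degree one.

**Definition 2.1.** Let $O\subset\mathbb R^d$ be open, let $K$ be a Lipschitz cone, and let $M\ge1$, $\rho>0$. An *$(M,\rho)$-chart of $O$ with model $K$* is a holomorphic map $\Theta$ from the unit ball of $\mathbb C^d$ to $\mathbb C^d$, real on $B_1$, such that

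$$M^{-1}\rho|y-y'|\le|\Theta(y)-\Theta(y')|\le M\rho|y-y'|$$

on the complex ball and $\{y\in B_1:\Theta(y)\in O\}=K\cap B_1$. Its *centre* is $\Theta(0)$.

A local real-analytic diffeomorphism from a cone to $O$ becomes a chart after composition with a small dilation. Also, for $0<\varepsilon\le1$, the map $\Theta(\varepsilon\,\cdot)$ is an $(M,\varepsilon\rho)$-chart with the same model.

The next definition is an analytic version of Dauge's corner domains [7].

**Definition 2.2.** The cone $\mathbb R^d$ has *depth* $0$. A Lipschitz cone $K$ has depth at most $j\ge1$ if there is a linear subspace $Z$ with $K+Z=K$ such that each point of $\overline K\setminus Z$ is the centre of a chart of $K$ whose model has depth at most $j-1$. A point of $\overline\Omega$ is an *analytic corner point* if it is the centre of a chart of $\Omega$ whose model has finite depth. We call $\Omega$ an *analytic corner domain* if all points of $\overline\Omega$ are of this kind.

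Every Lipschitz polyhedron is an analytic corner domain. Indeed, each tangent cone is bounded by finitely many hyperplanes through $0$. One takes their intersection for $Z$ and argues by induction on their number. Other examples are finite circular cylinders, solid circular cones, half balls, and planar domains bounded by analytic arcs that meet transversally.

Our main result is the following.

**Theorem 2.1.** *Let $\Omega$ be an analytic corner domain and let $\omega\subset\Omega$ have positive measure. There is a constant $C=C(\Omega,\omega)$ such that*

$$\|u\|_{L^2(\Omega)}\le e^{C\sqrt\lambda}\sum_{i=1}^{d-1}\|u_i\|_{L^1(\omega)}\qquad\text{for all }\lambda\ge1,\ u\in E_\lambda.$$

The rate cannot be improved in general (Remark 4.1). If one accepts a weaker rate, analyticity is needed only near the sharp corners.

**Theorem 2.2.** *Assume that each point of $\partial\Omega$ either is an analytic corner point, or has a neighbourhood in which $\Omega$ is the region above a graph with Lipschitz constant less than $1$. Then there is $\gamma\in[1/2,1)$ such that, for every $\omega\subset\Omega$ of positive measure and some $C=C(\Omega,\omega)$,*

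$$\|u\|_{L^2(\Omega)}\le e^{C\lambda^\gamma}\|u\|_{L^1(\omega)}\qquad\text{for all }\lambda\ge1,\ u\in E_\lambda.$$

Theorem 2.2 covers all $C^1$ domains, and all piecewise analytic planar domains without cusps. The two theorems have the following consequences.

**Corollary 2.1.** *Under the assumptions of Theorem 2.2, put $\beta=\gamma/(1-\gamma)$. For $0<T\le1$ and $u_0\in H$ there is $f\in L^2((0,T)\times\omega)^d$ with*

$$\|f\|_{L^2}\le e^{C/T^\beta}\|u_0\|$$

*such that the solution of (1.1) satisfies $u(T)=0$. In an analytic corner domain one can take $\beta=1$ and $f_d=0$.*

**Corollary 2.2.** *Assume in addition that $d\in\{2,3\}$. There is $C$ such that, for $0<T\le1$ and $u_0\in V$ with $\|\nabla u_0\|\le e^{-C/T^\beta}$, the Navier–Stokes system*

$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=f\mathbf 1_\omega,\quad\operatorname{div}u=0,\quad u|_{\partial\Omega}=0,\quad u(0)=u_0$$

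*has, for some $f\in L^2((0,T)\times\omega)^d$, a solution $u\in C([0,T];V)\cap L^2(0,T;D(\mathcal L))$ with $u(T)=0$. In an analytic corner domain one can again take $\beta=1$ and $f_d=0$.*

**Remark 2.1.** In a polyhedron these results also give boundary controls supported in any given open piece of a face. Attach a small flat simplex to that piece, extend $u_0$ by zero, control from inside the simplex, and restrict the solution to $\Omega$.

**Remark 2.2.** We do not treat arbitrary Lipschitz domains, acute or right-angled edges between non-analytic faces, or controllability to nonzero Navier–Stokes trajectories.

## 3. Three-sphere inequalities at conical points

This section proves the estimate on which Theorem 2.1 rests.

**Theorem 3.1.** *Let $K$ be a Lipschitz cone, $M\ge1$ and $n\ge2$. There exist $c\in(0,1/4)$ and $C\ge1$, depending only on $K,M,n$, with the following property. Let $\Theta$ be an $(M,\rho)$-chart of $\Omega$ with model $K$. Let $u\in E_\lambda$ satisfy $\|u\|\le1$, and let $v$ be a component of $u$. Then, for every measurable $S\subset B_c$ and $0<t\le1$,*

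$$\|v\|_{L^2(\Theta(tS))}\le C\Big(e^{C\rho N}\max_{1\le\tau\le2}\|v\|_{L^2(\Theta(\tau S))}\Big)^{c\,t^{1/n}}.\tag{3.1}$$

The bound $\|u\|\le1$ plays the role of the third sphere. The data are partial, since they concern one component on the dilates of an arbitrary set $S$. Halving $t$ multiplies the exponent by $2^{-1/n}$, which is as close to $1$ as we wish.

Here is a heuristic reason why such an exponent is needed. To control $u$ in $\Omega$, one must propagate smallness to distance about $1/N$ from the boundary. In a planar corner of angle $\vartheta<\pi$, an argument that ignores the boundary condition reaches distance $t$ with exponent $t^{\pi/\vartheta}$ at best, as the functions $\exp(-\mu z^{\pi/\vartheta})$ indicate. For a right angle this suggests only the rate $e^{C\lambda}$, which is too weak for the Lebeau–Robbiano method. We obtain the sharp rate because our exponent is $t^\kappa$ with $\kappa<1$, that is, it keeps a factor larger than $1/2$ at each dyadic step.

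### 3.1. Preliminaries

Set $\Pi_n=\{w\in\mathbb C:\operatorname{Re}w<0,\ |\operatorname{Im}w|<n\pi/2\}$.

**Lemma 3.1.** *Let $n\ge2$, $\mu\ge0$ and $0<m\le1$. Let $g$ be holomorphic on $\Pi_n$ with values in a Hilbert space. Assume that $|g(w)|\le\exp(\mu e^{\operatorname{Re}w})$ on $\Pi_n$, and that $|g(\log(\tau/4))|\le m$ for $1\le\tau\le2$. Then, with $c=c(n)>0$,*

$$\log|g(\log(t/4))|\le t^{1/n}(2\mu+c\log m)\qquad\text{for }0<t\le1.$$

*Proof.* The map $\zeta=e^{w/n}$ sends $\Pi_n$ onto the half disc $\mathbb D_+=\{|\zeta|<1,\ \operatorname{Re}\zeta>0\}$. There,

$$e^{\operatorname{Re}w}=|\zeta|^n\le|\zeta|^2\le\operatorname{Re}(2\zeta-\zeta^2).$$

So $\phi=\log|g|-\mu\operatorname{Re}(2\zeta-\zeta^2)$ is subharmonic and nonpositive in $\mathbb D_+$, and $\phi\le\log m$ on $I=[4^{-1/n},2^{-1/n}]$.

Let $\varpi$ be harmonic in $\mathbb D_+\setminus I$, equal to $1$ on $I$ and to $0$ on $\partial\mathbb D_+$. The maximum principle gives $\phi\le\varpi\log m$. By positivity and Hopf's lemma at $0$, we have $\varpi(\zeta)\ge c\zeta$ for $0<\zeta\le4^{-1/n}$. Now take $\zeta=(t/4)^{1/n}$. ∎

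Fix a Lipschitz cone $K$. Let $\mathcal V$ be the space of divergence-free fields in $H^1(B_1)^d$ that vanish almost everywhere outside $K$. Let $\mathcal V_c$ consist of those with compact support in $B_1$. Write $\nabla_1W=(W,\nabla W)$ and $\|\cdot\|_r=\|\cdot\|_{L^2(B_r)}$.

The next lemma is a Caccioppoli inequality of the type proved by Giaquinta and Modica [11]. We include the proof because the factor in front of $f$ matters.

**Lemma 3.2.** *Let $A$ be a real matrix-valued function on $B_1$ such that $|A|\le\Lambda$ and*

$$A(\xi_0,\xi)\cdot(\xi_0,\xi)\ge\Lambda^{-1}|\xi|^2-\Lambda|\xi_0|^2\qquad(\xi_0\in\mathbb R^d,\ \xi\in\mathbb R^{d\times d}).$$

*Suppose that $W\in\mathcal V$ and $f,G\in L^2(B_1)$ satisfy*

$$\int A\nabla_1W\cdot\nabla_1\varphi=\int f\cdot\varphi+G\cdot\nabla_1\varphi\qquad\text{for all }\varphi\in\mathcal V_c.$$

*Then, for $0<s<r\le1$ and with $C=C(K,\Lambda)$,*

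$$\|\nabla_1W\|_s\le C\big((r-s)^{-1}\|W\|_r+(r-s)\|f\|_r+\|G\|_r\big).$$

*Proof.* For each ball $B(x,\ell)$ meeting $K$ there is an open set $O$, star-shaped with respect to a ball of radius $\ell$, such that

$$K\cap B(x,\ell)\subset O\subset K\cap B(x,C_0\ell),\qquad C_0=C_0(K).$$

If the ball lies in $K$, take the ball itself. Otherwise take the part of $K$ in a sufficiently tall vertical cylinder of radius $2\ell$ centred at a point of $\partial K\cap B(x,\ell)$. By Bogovskii's theorem [10, Lemma III.3.1], each $g\in L^2(O)$ of mean zero equals $\operatorname{div}z$ for some $z\in H^1_0(O)^d$ with

$$\ell^{-1}\|z\|_{L^2}+\|\nabla z\|_{L^2}\le C\|g\|_{L^2}.$$

Let $s\le s_1<s_2\le r$ and $\ell=(s_2-s_1)/(2C_0)$. Choose smooth $\chi_k\ge0$ supported in balls $B(x_k,\ell)$, with $\ell/2$-separated centres $x_k\in B_{s_1}$ and $|\nabla\chi_k|\le C/\ell$, such that $\chi=\sum\chi_k$ is at most $1$ and equals $1$ on $B_{s_1}$.

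The function $\operatorname{div}(\chi_kW)=\nabla\chi_k\cdot W$ has mean zero. Let $z_k$ be the corresponding Bogovskii field and set $\varphi=\chi W-\sum z_k$. Then $\varphi\in\mathcal V_c$ is supported in $B_{s_2}$. The balls $B(x_k,C_0\ell)$ have bounded overlap, so

$$\|\varphi\|_r\le C\|W\|_r,\qquad\|\nabla_1\varphi-\chi\nabla_1W\|_r\le C\ell^{-1}\|W\|_r.$$

Testing with $\varphi$ and using Young's inequality gives

$$\|\nabla_1W\|_{s_1}^2\le\tfrac18\|\nabla_1W\|_{s_2}^2+C\big(\ell^{-2}\|W\|_r^2+\ell^2\|f\|_r^2+\|G\|_r^2\big).$$

Iterate this along the radii $r-2^{-k}(r-s)$. The resulting series converges, since $\ell^{-2}$ grows by the factor $4$ at each step. ∎

### 3.2. Main step of the proof of Theorem 3.1

**Proposition 3.1.** *Let $K,M,n,\Theta,u$ be as in Theorem 3.1. There exist $a\in(0,1)$ and $C$, depending only on $K,M,n$, such that the map*

$$w\longmapsto\mathcal G(w)=(\rho e^w)^{d/2}\,u\big(\Theta(ae^w\,\cdot)\big)\in L^2(B_1;\mathbb C^d),\qquad w<0,$$

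*extends holomorphically to $\Pi_n$, with*

$$\|\mathcal G(w)\|_1\le C\exp\big(C\rho Ne^{\operatorname{Re}w}\big).$$

*Proof.* There are four steps. In the first three, all constants depend only on $K$ and $M$.

• *Step 1: The dilated equations.* Put $Q=\rho^{-1}\nabla\Theta$ and $P=(\det Q)Q^{-1}$, and consider the Piola transform

$$U=\rho^{d/2}P\,(u\circ\Theta).$$

The matrices $Q^{\pm1}$ and $P^{\pm1}$ are holomorphic and bounded on the complex unit ball. The Piola transform preserves the divergence constraint, so $U\in\mathcal V$, and $\|U\|_1\le C\|u\|$. Conversely, since $\Omega$ is Lipschitz, each element of $\mathcal V_c$ is the transform of an element of $V$ supported in $\Theta(B_1)$.

Let $F$ be the transform of $\rho^2\mathcal Lu$. Changing variables in the definition of $\mathcal L$ gives

$$\int A\nabla_1U\cdot\nabla_1\varphi=\int BF\cdot\varphi\qquad(\varphi\in\mathcal V_c).$$

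The matrices $A$ and $B$ are polynomials in the entries of $Q^{\pm1}$ and $\nabla Q$. They are therefore holomorphic and bounded on the complex ball of radius $1/2$. On $B_{1/2}$, the matrix $A$ satisfies the assumptions of Lemma 3.2, because

$$\rho^{1+d/2}(\nabla u)\circ\Theta=P^{-1}(\nabla U)Q^{-1}+O(|U|).$$

For real $w<-1$, set $U_w=U(e^w\cdot)$ and $F_w=F(e^w\cdot)$. Since $K$ is a cone, $U_w\in\mathcal V$, and $\varphi(e^{-w}\cdot)\in\mathcal V_c$ whenever $\varphi\in\mathcal V_c$. Hence

$$\int A_w\nabla_1U_w\cdot\nabla_1\varphi=\int B_wF_w\cdot\varphi\qquad(\varphi\in\mathcal V_c),\tag{3.2}$$

where, with $J_w(\xi_0,\xi)=(e^w\xi_0,\xi)$,

$$A_w(y)=J_wA(e^wy)J_w,\qquad B_w(y)=e^{2w}B(e^wy).$$

Lemma 3.2 applies to $A_w$ uniformly in real $w<-1$. Moreover, $A_w$ and $B_w$ are holomorphic in the whole half-plane $\operatorname{Re}w<-1$, where $|A_w|\le C$ and $|B_w|\le Ce^{2\operatorname{Re}w}$. For any $b\ge1$ and real $w\le-b-1$, Cauchy's inequalities give

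$$|\partial_w^iA_w|\le C\,i!\,b^{-i},\qquad|\partial_w^iB_w|\le C\,i!\,b^{-i}e^{2(w+b)}\qquad\text{in }B_1.\tag{3.3}$$

• *Step 2: Differentiation in $w$.* Let $D=y\cdot\nabla$, and write $U^{(j)}=\partial_w^jU_w=D^jU_w$ and $F^{(j)}=\partial_w^jF_w$. We claim that $U^{(j)}\in\mathcal V$ and that, for $\varphi\in\mathcal V_c$,

$$
\begin{aligned}
\int A_w\nabla_1U^{(j)}\cdot\nabla_1\varphi
={}&\sum_{i=0}^j\binom ji\int(\partial_w^iB_w)F^{(j-i)}\cdot\varphi\\
&-\sum_{i=1}^j\binom ji\int(\partial_w^iA_w)\nabla_1U^{(j-i)}\cdot\nabla_1\varphi.
\end{aligned}\tag{3.4}
$$

Suppose that $D^iU\in H^1_{\rm loc}(B_{1/e})$ for all $i\le j$ and all $u\in E_\lambda$. This holds for $j=0$. By (2.1) the same is then true of $F$. Thus $U_w$ and $F_w$ are of class $C^j$ in $w<-1$ with values in $\mathcal V$, and of class $C^{j+1}$ with values in $L^2(B_1)$. Differentiating (3.2) gives (3.4).

Now subtract (3.4) at two nearby values of $w$ and apply Lemma 3.2. The difference quotients of $U^{(j)}$ in $w$ are bounded in $H^1_{\rm loc}(B_1)$. Hence $D^{j+1}U\in H^1_{\rm loc}(B_{1/e})$, and the claim follows by induction.

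• *Step 3: Bounds for the derivatives.* Fix $b\ge1$ and $w\le-b-1$, and put $\mu=1+\rho Ne^{w+b}$. We show that

$$\|U^{(k)}\|_{e^{-b}}\le Ce^{-dw/2}\,C_1^k\,(k/b+\mu)^k\qquad(k\ge0),\tag{3.5}$$

with $C$ and $C_1$ **independent of $b$**.

Fix $k$, and set $h=(k/b+\mu)^{-1}\le1$ and $r_j=e^{-jh}$. Then $r_k\ge e^{-b}$ and $hr_j/2\le r_j-r_{j+1}\le hr_j$. Define

$$X_j=\sup\|U^{(j)}\|_{r_j},\qquad Y_j=\sup\,r_j\|\nabla_1U^{(j)}\|_{r_{j+1}},$$

where the suprema are over all $u\in E_\lambda$ with $\|u\|\le1$. Since $U^{(j+1)}=y\cdot\nabla U^{(j)}$, we have $X_{j+1}\le Y_j$. By (2.1),

$$e^{2(w+b)}\|F^{(j)}\|_{r_j}\le(\rho Ne^{w+b})^2X_j\le h^{-2}X_j.$$

For $i\le j\le k$ we also have $\binom ji\,i!\,b^{-i}\le(k/b)^i\le h^{-i}$.

Apply Lemma 3.2 to (3.4) with the radii $r_{j+1}<r_j$, and use (3.3). For $j<k$ this yields

$$Y_j\le C\Big(h^{-1}\sum_{i=0}^jh^{-i}X_{j-i}+\sum_{i=1}^jh^{-i}Y_{j-i}\Big).$$

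Put $\sigma_0=X_0$ and $\sigma_{j+1}=h^{j+1}Y_j$. Then $h^jX_j\le\sigma_j$ and $\sigma_{j+1}\le2C(\sigma_0+\dots+\sigma_j)$. Therefore $h^kX_k\le(1+2C)^kX_0$. Since $X_0\le Ce^{-dw/2}$, we obtain (3.5).

• *Step 4: Summation.* Choose $b=\pi neC_1$. From (3.5) and the inequality $(k+b\mu)^k\le k!\,e^{k+b\mu}$, we get

$$\|\partial_w^kU_w\|_{e^{-b}}\le Ce^{-dw/2}e^{b\mu}\,k!\,(\pi n)^{-k}\qquad(w\le-b-1).$$

So $w\mapsto U_w\in L^2(B_{e^{-b}})$ is real-analytic on this half-line. Its Taylor series at $w$ converges on the disc of radius $n\pi/2$ and is bounded there by $2Ce^{-dw/2}e^{b\mu}$. These series define a holomorphic extension to $\Pi_n-b-1$.

Take $a=e^{-2b-1}$. For real $w<0$,

$$\mathcal G(w)(y)=e^{dw/2}P^{-1}(ae^wy)\,U_{w-b-1}(e^{-b}y).$$

The right-hand side is holomorphic in $\Pi_n$. The stated bound follows from the series centred at $\operatorname{Re}w-b-1$. ∎

### 3.3. Proof of Theorem 3.1

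Let $S\subset B_{a/4}$. Take the component of $\mathcal G(w)$ corresponding to $v$, restrict it to $4S/a$, and divide it by a sufficiently large constant. The resulting holomorphic function $g$ satisfies $|g(w)|\le\exp(C\rho Ne^{\operatorname{Re}w})$ on $\Pi_n$. By a change of variables,

$$C^{-1}\|v\|_{L^2(\Theta(\tau S))}\le|g(\log(\tau/4))|\le\|v\|_{L^2(\Theta(\tau S))}\le1\qquad(0<\tau\le2).$$

Lemma 3.1 now gives (3.1). If the maximum in (3.1) is zero, let $m\to0$ in that lemma. ∎

## 4. Proofs of the spectral inequalities

In this section, $u\in E_\lambda$ satisfies $\|u\|=1$ and $v$ is a component of $u$. No constant depends on $u$ or $\lambda$.

### 4.1. Two lemmas

The first lemma handles the interior of $\Omega$.

**Lemma 4.1.** *There is a harmonic function $\Psi$ on $\mathbb R\times\Omega$ with $\Psi(0,\cdot)=u$ such that, for $x\in\Omega$, $0<r\le\delta(x)$ and $0<\sigma<1$,*

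$$|\Psi|\le C_\sigma\,r^{-d/2}e^{Nr}\qquad\text{in }B((0,x),\sigma r)\subset\mathbb R^{d+1}.\tag{4.1}$$

*Consequently, for each compact $\Omega'\subset\Omega$ and each $\omega\subset\Omega$ of positive measure, there are $C$ and $\alpha\in(0,1)$ such that*

$$\|v\|_{L^\infty(\Omega')}\le e^{CN}\|v\|_{L^1(\omega)}^\alpha.\tag{4.2}$$

*Proof.* Write $u=\sum a_j\phi_j$, where $-\Delta\phi_j+\nabla p_j=\lambda_j\phi_j$. The pressures $p_j$ are harmonic. Hence $\psi_j=-\lambda_j^{-1}\Delta\phi_j$ satisfies $\Delta\psi_j=\Delta\phi_j=-\lambda_j\psi_j$. It follows that

$$\Psi(s,\cdot)=u+\sum a_j\big(\cosh(s\sqrt{\lambda_j})-1\big)\psi_j=u-\Delta_xq(s)$$

is harmonic, where $q(s)=\mathcal L^{-1}(\cosh(s\sqrt{\mathcal L})-1)u$. Note that $\|q(s)\|\le s^2e^{N|s|}$. Apply the mean value property with a radial mollifier of radius $(1-\sigma)r$, and integrate by parts twice in $x$. This gives (4.1).

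By the interior estimates for harmonic functions, $|\nabla^kv|\le e^{CN}C^kk!$ on each compact subset of $\Omega$. We now use Vessella's theorem [21], as stated in [1, Theorem 4]. It says that if $f$ is analytic with $|\nabla^kf|\le M_0\,k!\,(\varrho R)^{-k}$ in $B_{2R}$, and $E\subset B_R$ has positive measure, then

$$\|f\|_{L^\infty(B_R)}\le C\Big(\frac1{|E|}\int_E|f|\Big)^\alpha M_0^{1-\alpha},$$

where $C$ and $\alpha\in(0,1)$ depend only on $d$, $\varrho$ and $|E|/|B_R|$. Apply this in a ball centred at a density point of $\omega$, and then along finitely many chains of balls that reach all of $\Omega'$. This gives (4.2). ∎

The second lemma carries a lower bound for $v$ away from the boundary by finitely many dilations. For $x\in\Omega$ and $\eta>0$, set

$$\mathcal E_\eta(x)=\delta(x)^{-1/3}\Big(1+\log\frac1{\|v\|_{L^2(B(x,\eta\delta(x)))}}\Big)\in(0,\infty].$$

This quantity is nonincreasing in $\eta$.

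**Lemma 4.2.** *Let $K$ have finite depth and let $M\ge1$. There exist $c,C>0$, depending only on $K$ and $M$, with the following property. Let $\Theta$ be an $(M,\rho)$-chart of $\Omega$ with model $K$ and $\rho\le1$. For every $x\in\Theta(K\cap B_c)$ and $0<\eta\le c$, there is $x'\in\Theta(K\cap B_1)$ such that*

$$\delta(x')\ge c\rho,\qquad\mathcal E_{C\eta}(x')\le C\big(\mathcal E_\eta(x)+N\big).$$

*Proof.* For $B(y,r)\subset B_1$ we have

$$B(\Theta(y),\rho r/M)\subset\Theta(B(y,r))\subset B(\Theta(y),M\rho r).\tag{4.3}$$

If $K=\mathbb R^d$, we may therefore take $x'=x$.

We argue by induction on the depth. Let $K\ne\mathbb R^d$, and let $Z$ be as in Definition 2.2. Then $Z\subset\partial K$, and (4.3) gives

$$M^{-1}\rho\operatorname{dist}(y,\partial K)\le\delta(\Theta(y))\le M\rho\operatorname{dist}(y,\partial K)\qquad(y\in K\cap B_{1/2}).\tag{4.4}$$

• *Step 1: Using the induction hypothesis.* The set $\Sigma=\overline K\cap Z^\perp\cap\partial B_1$ is compact. Each $p\in\Sigma$ is the centre of an $(M_p,\rho_p)$-chart $\Xi_p$ of $K$ whose model $K_p$ has smaller depth. We may assume that $M_p\rho_p\le1$. Let $c_p$ be the constant given by the induction hypothesis for $K_p$ and $MM_p$. Cover $\Sigma$ by finitely many of the sets $\Xi_p(B_{c_p})$.

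Write $x=\Theta(z+s\sigma)$ with $z\in Z$, $\sigma\in\Sigma\cap K$, $|z|<c$ and $0<s<c$. Choose $p$ in the finite family with $\sigma\in\Xi_p(B_{c_p})$. If $c<1/6$, then $\Theta(z+s\,\Xi_p(\cdot))$ is an $(MM_p,s\rho_p\rho)$-chart of $\Omega$ with model $K_p$.

The induction hypothesis gives a point $x_1=\Theta(z+y_1)$, with $y_1\in K$ and $|y_1|\le2s$, such that

$$\delta(x_1)\ge c_1s\rho,\qquad\mathcal E_{\eta_1}(x_1)\le C_1(\mathcal E_\eta(x)+N),\qquad\eta_1=C_1\eta.\tag{4.5}$$

Here $c_1$ and $C_1$ depend only on $K$ and $M$. By (4.4), the distance $\ell=\operatorname{dist}(y_1,\partial K)$ satisfies $c_1s/M\le\ell\le2s$.

• *Step 2: Dilation about $z$.* The map $\Theta(z+\cdot/2)$ is an $(M,\rho/2)$-chart with model $K$. So (3.1), with $n=3$, holds for the map $\Theta(z+\cdot)$ and all $S\subset B_{c_0}$, where $c_0=c_0(K,M)<1/8$.

Take $c$ so small that $t=4s/c_0\le1$ and $M^2\eta_1\le1$. Set

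$$S=t^{-1}B(y_1,M^2\eta_1\ell)\subset B_{c_0}.$$

Let $\tau\in[1,2]$ realize the maximum in (3.1), and put $x'=\Theta(z+\tau y_1/t)$. By (4.3) and (4.4),

$$\delta(x')\ge\frac{\rho\tau\ell}{Mt}\ge\frac{c_0c_1}{4M^2}\,\rho,\qquad\delta(x_1)\le M\rho t,$$

and

$$B(x_1,\eta_1\delta(x_1))\subset\Theta(z+tS),\qquad\Theta(z+\tau S)\subset B(x',M^4\eta_1\delta(x')).$$

Let $m_1$ and $m'$ be the $L^2$ norms of $v$ on these two balls. Then (3.1) gives $m_1\le C(e^{C\rho N}m')^{c_2t^{1/3}}$ with $c_2=c_2(K,M)>0$. Taking logarithms and using $\rho\le\rho^{1/3}$, we obtain

$$1+\log\frac1{m'}\le C\rho N+Ct^{-1/3}\Big(1+\log\frac1{m_1}\Big)\le C\rho^{1/3}\big(N+\mathcal E_{\eta_1}(x_1)\big).$$

Divide by $\delta(x')^{1/3}$ and use (4.5). ∎

### 4.2. Proof of Theorem 2.1

Write $u'=(u_1,\dots,u_{d-1})$. The field $u$, extended by zero, is divergence-free in $\mathbb R^d$. Hence $u_d=-\operatorname{div}'\int_{-\infty}^{x_d}u'$, and

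$$\|u_d\|^2=\int\nabla'u_d\cdot\Big(\int_{-\infty}^{x_d}u'\Big)\le(\operatorname{diam}\Omega)\,N\|u'\|.$$

Thus $1=\|u'\|^2+\|u_d\|^2\le CN\|u'\|$. So some component $v=u_i$ with $i<d$ satisfies $\|v\|\ge c/N$.

Cover $\overline\Omega$ by finitely many of the sets $\Theta(B_c)$ from Lemma 4.2. Fix $\eta\le1/2$ so small that the lemma applies in each of them, with $C\eta\le1/2$.

By Hardy's inequality and (2.1),

$$\|v\|_{L^2(\{\delta<r\})}\le Cr\|\nabla v\|\le CrN.\tag{4.6}$$

Choose $r=c'N^{-2}$ with $c'$ small. Then $\|v\|_{L^2(\{\delta\ge r\})}\ge c/(2N)$. The set $\{\delta\ge r\}$ is covered by at most $Cr^{-d}$ balls $B(x,\eta r)$ with $\delta(x)\ge r$. On one of them, the $L^2$ norm of $v$ is at least $cN^{-d-1}$. For its centre $x$,

$$\mathcal E_\eta(x)\le CN^{2/3}(1+\log N)\le CN.$$

Lemma 4.2 gives a point $x'$ with $\delta(x')\ge c$ and $\mathcal E_{1/2}(x')\le CN$. Therefore

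$$\|v\|_{L^\infty(\{\delta\ge c/2\})}\ge e^{-CN}.$$

By (4.2), $\|v\|_{L^1(\omega)}\ge e^{-CN}$ with a larger $C$, which is the assertion. ∎

**Remark 4.1.** The rate is sharp. Rescaled solenoidal fields with disjoint supports and the min–max principle show that $\dim E_\lambda\ge cN^d$ for large $N$. So some $u\in E_\lambda$ with $\|u\|=1$ vanishes to order $k\ge c'N$ at a given point $x_0\in\Omega$. The derivative bounds in the proof of Lemma 4.1 give $|u(x)|\le e^{CN}(C|x-x_0|)^k$ near $x_0$. This is at most $e^{-N}$ on a ball independent of $\lambda$.

### 4.3. Proof of Theorem 2.2

Let $x_0$ be a boundary point of the second kind. There exist a unit vector $\nu$, an angle $\theta_0\in(\pi/4,\pi/2]$ and $R>0$ such that

$$B(p+t\nu,t\sin\theta_0)\subset\Omega\qquad\text{for }p\in\overline\Omega\cap B(x_0,R),\ 0<t\le R.\tag{4.7}$$

Cover $\overline\Omega$ by finitely many such balls $B(x_0,R/2)$ and finitely many sets $\Theta(B_c)$. Fix $\eta$ as in Section 4.2.

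Let $v$ be a component with $\|v\|\ge d^{-1/2}$. This time (4.6) allows us to take $r=c'/N$. We find a point $x$ with $\delta(x)\ge r$ and $\|v\|_{L^2(B(x,\eta r))}\ge cr^{d/2}$. If $x$ lies in one of the sets $\Theta(B_c)$, we conclude as in Section 4.2.

Otherwise $x$ lies in one of the balls $B(x_0,R/2)$. Pick $\tilde x\in B(x,\eta r)$ with $|v(\tilde x)|\ge c$, and put $p=\tilde x-r\nu/2\in\overline\Omega$. Fix $\theta\in(\pi/4,\theta_0)$, and set

$$\kappa=\frac{\pi}{2\theta}\in(1,2),\qquad R'=\frac{R\cos\theta}2.$$

We may assume that $r\le R'$, so that $p\in B(x_0,R)$.

A function harmonic in a ball, restricted to a diameter, extends holomorphically to the complex disc of the same radius. On each smaller concentric disc, the extension is bounded by a constant times the supremum over the ball. Both facts follow from the expansion in homogeneous harmonic polynomials. By (4.1) and (4.7), for $0<t\le R$ the function $\zeta\mapsto v(p+\zeta\nu)$ thus extends to the disc $|\zeta-t|\le t\sin\theta$, where it is bounded by $Ct^{-d/2}e^{Nt}$. A point $\zeta$ with $|\arg\zeta|<\theta$ belongs to the disc with $t=|\zeta|/\cos(\arg\zeta)$.

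It follows that $g(\zeta)=v(p+(r/4+\zeta)\nu)$ is holomorphic in the sector $\{|\arg\zeta|<\theta,\ |\zeta|<R'\}$, and

$$|g(\zeta)|\le CN^{d/2}e^{CN\operatorname{Re}\zeta},\qquad|g(r/4)|\ge c.$$

Let $m=\min\{1,\max_{[R'/4,R'/2]}|g|\}$. The map $\zeta\mapsto(\zeta/R')^\kappa$ sends the sector onto $\mathbb D_+$. The argument of Lemma 3.1, applied to $\log|g|-\log(CN^{d/2})-CN\operatorname{Re}\zeta$, gives

$$-C(1+\log N)\le cr^\kappa\log m.$$

Hence $m\ge\exp(-CN^\kappa(1+\log N))$. By (4.7), the segment $[R'/4,R'/2]$ corresponds to points in a fixed compact subset of $\Omega$. The theorem now follows from (4.2), for any $\gamma\in[1/2,1)$ such that $2\gamma$ exceeds the finitely many values of $\kappa$. ∎

## 5. Null controllability

### 5.1. Proof of Corollary 2.1

We use the abstract form of the Lebeau–Robbiano method given by Miller [17]. Let $\mathcal L\ge0$ be self-adjoint, let $\mathcal B$ be a bounded operator between Hilbert spaces, and let $0<\gamma<1$. If $\|u\|\le e^{C\lambda^\gamma}\|\mathcal Bu\|$ for all $u\in E_\lambda$ and $\lambda\ge1$, then, with $\beta=\gamma/(1-\gamma)$,

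$$\|e^{-T\mathcal L}\phi\|^2\le e^{C'/T^\beta}\int_0^T\|\mathcal Be^{-t\mathcal L}\phi\|^2\,dt\qquad(\phi\in H,\ 0<T\le1).$$

Take $\mathcal Bu=u|_\omega\in L^2(\omega)^d$ and apply Theorem 2.2. In an analytic corner domain, take instead $\mathcal Bu=(u',0)|_\omega$ and $\gamma=1/2$, and apply Theorem 2.1.

By duality, the last inequality gives null controllability of $\partial_tu+\mathcal Lu=\mathcal B^*f$ with the stated cost. This equation is the projection of (1.1) onto $H$, with $f_d=0$ in the second case. ∎

### 5.2. Proof of Corollary 2.2

We use a time iteration in the spirit of the source term method of Liu, Takahashi and Tucsnak [16]. In a bounded Lipschitz domain of dimension $2$ or $3$,

$$\|\nabla u\|_{L^3}\le C\|\mathcal Lu\|\qquad(u\in D(\mathcal L));$$

see [2, 18]. Let $\mathcal X=C([0,\tau];V)\cap L^2(0,\tau;D(\mathcal L))$, where $\tau\le1$. Since $V\subset L^6$, we have

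$$\|u\cdot\nabla\tilde u\|_{L^2((0,\tau)\times\Omega)}\le C\|u\|_{\mathcal X}\|\tilde u\|_{\mathcal X}.$$

Put $\varepsilon=\|\nabla u_0\|+\|f\|_{L^2}$. The solution of (1.1) has norm at most $C\varepsilon$ in $\mathcal X$. If $\varepsilon$ is small, the contraction principle gives a Navier–Stokes solution with the same data, which differs from it by at most $C\varepsilon^2$ in $\mathcal X$. These constants are independent of $\tau$.

Split $[0,T)$ into consecutive intervals $[t_k,t_{k+1})$, $k\ge0$, of lengths $c_\beta T(2/3)^{k/\beta}$, where $c_\beta=1-(2/3)^{1/\beta}$. On the $k$-th interval, use the control $f_k$ of Corollary 2.1 that drives $u(t_k)$ to zero for the linear system.

Set $\varepsilon_k=\|\nabla u(t_k)\|$ and $b_k=CT^{-\beta}(3/2)^k$, with $C$ large. Whenever $e^{b_k}\varepsilon_k\le1$, the solution exists on the $k$-th interval, and there

$$\|f_k\|_{L^2}+\|u\|_{\mathcal X}\le e^{b_k}\varepsilon_k,\qquad\varepsilon_{k+1}\le(e^{b_k}\varepsilon_k)^2.$$

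If $\varepsilon_k\le e^{-4b_k}$, then $\varepsilon_{k+1}\le e^{-6b_k}=e^{-4b_{k+1}}$. So the construction continues for all $k$ as soon as $\varepsilon_0\le e^{-4b_0}$. The norms of the controls and of the solution on the successive intervals are then summable, and $u(t)\to0$ in $V$ as $t\to T$. ∎
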